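# Lipschitz extension of pluricanonical forms and closed positive currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Twisted pluricanonical forms, closed positive currents in adjoint classes and singular Kähler–Einstein measures can be carried along a smooth family at a speed bounded by the Kodaira–Spencer form. The constant is 1, in every degree and every dimension. As an application, Cauchy sequences of manifolds of general type, for a distance of Teichmüller type, have only klt stable limits.*

## §0 Introduction

This article studies how fast pluricanonical forms and canonical metrics have to move when the complex structure moves.

Let $p:\mathcal X\to\mathbb D$ be a proper holomorphic submersion with connected fibers $X_t$ of dimension $n\ge1$. We call it a *Kähler family* if $\mathcal X$ is Kähler, and a *projective family* if $\mathcal X$ carries a positive line bundle. Siu [20] proved that in a projective family every pluricanonical form $u$ on $X_0$ has an extension $U$ to $\mathcal X$. Berndtsson and Păun [4] obtained the Ohsawa–Takegoshi type estimate
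$$\int_{\mathcal X}|U|^{2/m}\le C_0\int_{X_0}|u|^{2/m},\tag{1}$$
with $C_0$ independent of the degree $m$, together with versions for twisted forms and for metrics. The best value of $C_0$ follows from [5], [11]. Siu's theorem was recently established for Kähler families by Li, Păun, Wang and Zhou [14]; see [15], [18] for logarithmic and twisted versions.

Inequality (1) is an upper bound, averaged over the base. It does not say that $U$ resembles $u$ on any prescribed nearby fiber. There is a similar gap for singular Kähler–Einstein metrics. They satisfy uniform bounds in families [10] and vary plurisubharmonically [14]. But, as stressed in [14, §2.3], neither fiberwise regularity nor the minimal model program controls their derivatives in the direction of the base. We prove here an estimate that covers both situations.

We first fix some notation. Let $V$ be *any* smooth lift of type $(1,0)$ of $\partial/\partial t$. In local coordinates $(t,z)$ we write $V=\partial_t+\sum v^a\partial_a$. Then $\kappa=\bar\partial V|_{X_t}$ represents the Kodaira–Spencer class, and
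$$q_V:=\operatorname{tr}(\kappa\circ\bar\kappa)=\sum_{a,b}\partial_{\bar b}v^a\;\overline{\partial_{\bar a}v^b}$$
is a real function on $\mathcal X$. Its definition involves no metric, and $q_V\le|\kappa|_g^2$ for every hermitian metric $g$ on the fiber. Given a smooth closed semi-positive $(1,1)$-form $\beta=i\sum\beta_{j\bar k}\,dw^j\wedge d\bar w^k$ on $\mathcal X$, we set
$$Q:=q_V+\sum\beta_{j\bar k}V^j\overline{V^k},\qquad k(t):=\max\big(0,\max_{X_t}Q\big)^{1/2}.$$

A smooth path $\gamma:[0,1]\to\mathbb D$ has partial lengths
$$\ell(a,b):=\int_a^b k(\gamma(s))\,|\gamma'(s)|\,ds .$$
The flow of $\gamma'V+\overline{\gamma'V}$ gives diffeomorphisms $f_s:X_{\gamma(0)}\to X_{\gamma(s)}$. We compare probability measures by the Hellinger distance $d(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_{L^2}$, which satisfies $d^2\le\|\mu-\nu\|_{L^1}\le2d$.

Finally, if $(L,e^{-\varphi_L})$ is a hermitian line bundle, a section $u$ of $mK_{X_t}+L$ defines the measure $\mu_u:=|u|^{2/m}e^{-\varphi_L/m}$ on $X_t$.

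**0.1 Theorem.** *Let $p$ be a Kähler family and $m\ge1$. Let $L\to\mathcal X$ be a line bundle with a smooth semi-positively curved metric, and put $\beta=\frac im\partial\bar\partial\varphi_L$. Let $u_0$ be a section of $mK_{X_{\gamma(0)}}+L$ such that $\mu_{u_0}$ has mass $1$. Then $u_0$ belongs to a continuous family $u_s\in H^0(X_{\gamma(s)},mK_{X_{\gamma(s)}}+L)$ such that:*

*(i) each $\mu_{u_s}$ has mass $1$;*

*(ii) $d\big(f_a^*\mu_{u_a},f_b^*\mu_{u_b}\big)\le\ell(a,b)$ for all $a\le b$.*

Since the constant does not depend on $m$, we can pass to currents. Call a measure $\mu=e^\varphi d\lambda(z)$ on a fiber *$\beta$-positive* if its local weights are quasi-psh and $\beta+i\partial\bar\partial\varphi\ge0$. Let $\mathcal P(X_t,\beta)$ be the set of $\beta$-positive probability measures. It is compact for $d$. The map $\mu\mapsto\beta+i\partial\bar\partial\varphi$ identifies it with the set of closed positive currents in $2\pi c_1(K_{X_t})+\{\beta\}$.

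**0.2 Theorem.** *Let $p$ be a projective family, $L$ as above, and $\beta=\frac il\partial\bar\partial\varphi_L$ for some integer $l\ge1$. Every $\mu_0\in\mathcal P(X_{\gamma(0)},\beta)$ belongs to a family $\mu_s\in\mathcal P(X_{\gamma(s)},\beta)$ with*
$$d(f_a^*\mu_a,f_b^*\mu_b)\le\ell(a,b)\qquad\text{for all }a\le b.$$
*In particular, the Hausdorff distance between $\mathcal P(X_{\gamma(0)},\beta)$ and $f_1^*\mathcal P(X_{\gamma(1)},\beta)$ is at most $\ell(0,1)$.*

When the class $2\pi c_1(K_{X_t})+\{\beta\}$ is big, $\mathcal P(X_t,\beta)$ has a distinguished element $\mu_t^{\rm KE}$ [6]. Its current $T$ has minimal singularities, and the non-pluripolar product $\langle T^n\rangle$ is proportional to $\mu^{\rm KE}_t$. For $\beta=0$ it is the normalized Kähler–Einstein volume form of the canonical model.

**0.3 Theorem.** *Let $\omega$ be a Kähler form on $\mathcal X$, and let $\beta=\eta\omega$ with $\eta\ge0$. Assume that $2\pi c_1(K_{X_t})+\{\beta\}$ is big for all $t$. Then $\int_{X_t}Q\,d\mu_t^{\rm KE}\ge0$, and*
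$$d\big(f_a^*\mu^{\rm KE}_{\gamma(a)},f_b^*\mu^{\rm KE}_{\gamma(b)}\big)\le\int_a^b\Big(\int_{X_{\gamma(s)}}Q\,d\mu^{\rm KE}_{\gamma(s)}\Big)^{1/2}|\gamma'(s)|\,ds\le\ell(a,b).\tag{2}$$

Nothing is assumed about the base loci or the singularities of the canonical models, which may change with $t$. The constant in the first inequality is optimal (Remark B.3).

These results suggest a definition. For projective manifolds $X,X'$, consider finite chains of projective families, lifts and paths leading from $X$ to $X'$, with $\beta=0$. Let $d_T(X,X')\in[0,\infty]$ be the infimum of their total lengths. For curves $q_V=|\kappa|^2$, so this is the classical construction of the Teichmüller distance on the moduli space. Unlike the Weil–Petersson distance [23], that distance puts nodal curves infinitely far away. Our last theorem extends this fact to all dimensions.

**0.4 Theorem.** *Let $(X_j)$ be a sequence of projective manifolds of general type which is Cauchy for $d_T$. Let $\mathcal Y\to B$ be a stable family in the sense of Kollár and Shepherd-Barron* [13]*, and let $b_j\to b$ be points of $B$ such that $Y_{b_j}$ is the canonical model of $X_j$. Then $Y_b$ is normal and has klt singularities.*

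For Calabi–Yau degenerations and the Weil–Petersson metric, finite distance criteria go back to C.-L. Wang [22]. Our argument is of a different kind: it uses Theorem 0.2 for all currents at once.

The main tool is the energy inequality A.1.1. Its computation is a variant, for arbitrary lifts and singular weights, of the second variation formulas of Berndtsson [3] and Schumacher [19]. Lie derivatives of pluricanonical forms were used for infinitesimal extension by Cao and Păun [8].

We should say plainly what is not achieved. The qualitative extension theorem is an input here, and we do not enlarge the class of families whose plurigenera are known to be constant. In particular, we were not able to treat arbitrary deformations of Moishezon manifolds.

Theorem 0.1 is proved in §A, Theorems 0.2 and 0.3 in §B, and Theorem 0.4 in §C.

## §A. Proof of theorem 0.1

We will use the following known results. Part (a) is in [20], [17] for projective families. For Kähler families it is [14, Theorem 1.2] when $L$ is trivial, and a case of [18, Theorem 1.1] in general. Part (b) is the theorem of [16] with the optimal constant of [5], [11], in the Kähler form of [7], [24].

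**A.0 Theorem.** *Let $p$ be a Kähler family and $t_0\in\mathbb D$.*

*(a) If $L$ has a smooth semi-positively curved metric, every section of $mK_{X_{t_0}}+L$ extends to a section of $mK_{\mathcal X/\mathbb D}+L$.*

*(b) Let $D_r\Subset\mathbb D$ be the disk of center $t_0$ and radius $r$. Let $(F,e^{-\psi})$ be a line bundle on $p^{-1}(D_r)$ with a semi-positively curved singular metric, such that $\psi|_{X_{t_0}}\not\equiv-\infty$. Every $L^2$ holomorphic section $u$ of $K_{X_{t_0}}+F$ has a holomorphic extension $U$ with*
$$\int_{D_r}d\lambda(t)\int_{X_t}|U|^2e^{-\psi}\le\pi r^2\int_{X_{t_0}}|u|^2e^{-\psi}.$$

The minimization argument of [4, §A] then shows that every nonzero section $u$ of $mK_{X_{t_0}}+L$ has an extension $U$ over $D_r$ with
$$\int_{D_r}d\lambda(t)\int_{X_t}\mu_U\le\pi r^2\int_{X_{t_0}}\mu_u.\tag{3}$$
We recall the argument. By (a) and Montel's theorem there is an extension $U$ minimizing the left side. Denote the two sides of (3) by $\alpha$ and $\alpha_0$. Apply (b) with $\psi=\frac{m-1}m\log|U|^2+\frac1m\varphi_L$. By Hölder's inequality the new extension has integral at most $\alpha_0^{1/m}\alpha^{1-1/m}$. Minimality gives $\alpha\le\alpha_0$.

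### §A.1 An energy inequality

No Kähler hypothesis is needed in this subsection. A relative volume form $\mu=e^\varphi d\lambda(z)$ is called *$\beta$-positive on $\mathcal X$* if its weights are quasi-psh in $(t,z)$ and $\beta+i\partial\bar\partial\varphi\ge0$ on the total space. We write
$$h=\sqrt\mu,\qquad M(t)=\int_{X_t}\mu,\qquad \delta=\sum_a\partial_av^a .$$
The Lie derivative of the relative half-density $h$ along $V$ is given locally by $Dh=Vh+\frac12\delta h$. Locally $h$ is a smooth multiple of a bounded psh function, so $h\in W^{1,2}_{\rm loc}$.

**A.1.1 Proposition.** *If $\mu$ is $\beta$-positive on $\mathcal X$, then in the sense of distributions on $\mathbb D$*
$$4\int_{X_t}|Dh|^2\le\frac{\partial^2M}{\partial t\,\partial\bar t}+\int_{X_t}Q\,\mu.\tag{4}$$

*Proof.* Let $\mathcal L$ be the Lie derivative along $V$ on relative densities $\rho\,d\lambda(z)$:
$$\mathcal L\rho=V\rho+\delta\rho=\partial_t\rho+\sum\partial_a(v^a\rho).$$
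Integration along the fibers turns $\mathcal L$ into $\partial_t$ and $\overline{\mathcal L}$ into $\partial_{\bar t}$.

Put $w^a=\overline Vv^a$. The vertical field $\sum w^a\partial_a$ is the $(1,0)$-part of $[\overline V,V]$, so it is globally defined. Commuting derivatives gives
$$\overline V\delta=\sum_a\partial_aw^a-\sum_{a,b}(\partial_a\overline{v^b})\,\partial_{\bar b}v^a=\sum_a\partial_aw^a-q_V.$$
It follows that
$$\overline{\mathcal L}\mathcal L\rho=P\rho-q_V\rho+\sum_a\partial_a(w^a\rho),\tag{5}$$
where
$$P\rho:=\sum_{j,k}\rho_{j\bar k}V^j\overline{V^k}+\bar\delta\,V\rho+\delta\,\overline V\rho+|\delta|^2\rho$$
and $j,k$ run over all the coordinates $(t,z)$.

By (5), $P$ is a globally defined linear operator with smooth coefficients, and (5) holds for distributions. Its last term is a vertical divergence. Therefore
$$\partial_t\partial_{\bar t}M=p_*\big(P\mu-q_V\mu\big).\tag{6}$$

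If $\varphi$ is smooth, then
$$Pe^\varphi=\Big(\sum\varphi_{j\bar k}V^j\overline{V^k}+|V\varphi+\delta|^2\Big)e^\varphi,\qquad 2Dh=(V\varphi+\delta)h.$$
So $\beta$-positivity yields
$$P\mu+(Q-q_V)\mu\ge4|Dh|^2.\tag{7}$$

In general, write locally $\beta=i\partial\bar\partial\psi$. Regularize the psh function $\varphi+\psi$ by convolution and subtract $\psi$. This gives smooth $\beta$-positive $\mu_\varepsilon$ decreasing to $\mu$. The left side of (7) for $\mu_\varepsilon$ converges in the sense of distributions. Hence $Dh_\varepsilon$ is bounded in $L^2_{\rm loc}$ and converges weakly to $Dh$. By lower semicontinuity of the norm, (7) holds for $\mu$. Inserting (7) in (6) gives (4). ∎

### §A.2 Extension to first order

We return to the hypotheses of Theorem 0.1. By A.0 (a), the spaces $H^0(X_t,mK_{X_t}+L)$ form a holomorphic vector bundle on $\mathbb D$. We fix a frame $e_1,\dots,e_N$ and identify $u\in\mathbb C^N$ with $g_u=\sum u_je_j$. Let $\mathsf M(t,u)$ be the mass of the corresponding measure on $X_t$. This function is continuous, and comparable to $|u|^{2/m}$ locally uniformly in $t$.

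For $u\ne0$ and $w\in\mathbb C^N$ we define on $X_t$
$$\Lambda:=g_w+Vg_u+(m\delta-V\varphi_L)g_u,\qquad I(t,u,w):=\frac1{m^2}\int_{X_t}|\Lambda|^2|g_u|^{\frac2m-2}e^{-\varphi_L/m}\in[0,\infty].$$
Suppose that $U$ is a holomorphic $\mathbb C^N$-valued function with $U(t)=u$ and $U'(t)=w$. Then the weight $\varphi$ of $\mu_U$ satisfies $V\varphi+\delta=\Lambda/(mg_u)$ on $X_t\cap\{g_u\neq0\}$. This shows that $\Lambda$ is a global smooth section of $mK_{X_t}+L$. It also shows that for $\mu=\mu_U$ the left side of (4) equals $I(t,U(t),U'(t))$ almost everywhere.

The function $I$ is convex in $w$. By Fatou's lemma it is lower semicontinuous on $\{u\neq0\}$. Moreover, locally uniformly in $t$,
$$|w|\le C\big(|u|+|u|^{1-\frac1m}I(t,u,w)^{1/2}\big).\tag{8}$$
Indeed, for fixed smooth metrics we have $|g_u|\le C|u|$, hence $\|\Lambda\|_{L^2}\le C|u|^{1-1/m}I^{1/2}$. On the other hand $\|\Lambda\|_{L^2}\ge C^{-1}|w|-C|u|$.

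**A.2.1 Lemma.** *For every $t_0\in\mathbb D$ and $u\ne0$ there is $w\in\mathbb C^N$ with*
$$I(t_0,u,w)\le k(t_0)^2\,\mathsf M(t_0,u).$$

*Proof.* By homogeneity we assume $\mathsf M(t_0,u)=1$. For small $r$, let $U_r$ be an extension satisfying (3). For $|\zeta|<1$ and $t=t_0+r\zeta$, put
$$W_r(\zeta)=U_r(t),\quad w_r(\zeta)=U_r'(t),\quad M_r(\zeta)=\mathsf M(t,W_r),\quad I_r(\zeta)=I(t,W_r,w_r).$$
Let $k_r=\sup_{D_r}k$. Then $M_r(0)=1$ and $\int_{\mathbb D}M_r\le\pi$, while (4) reads
$$\partial_\zeta\partial_{\bar\zeta}M_r\ge r^2\big(I_r-k_r^2M_r\big).$$

For $0<\theta<1$, Jensen's formula integrated over the radii gives
$$\int_{|\zeta|<\theta}M_r-\pi\theta^2M_r(0)=\int_{|\zeta|<\theta}G_\theta\,\partial_\zeta\partial_{\bar\zeta}M_r,\qquad G_\theta:=\theta^2\log\frac{\theta^2}{|\zeta|^2}-\theta^2+|\zeta|^2.$$
As $\theta\to1$, the functions $G_\theta\geq0$ increase to $G:=G_1$. This function is positive, integrable, and tends to $0$ at the boundary. The limit of the left side is nonpositive, so
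$$\int_{\mathbb D}G\,I_r\le k_r^2\int_{\mathbb D}G\,M_r.\tag{9}$$

The subharmonic functions $|W_r|^{2/m}$ are bounded in $L^1(\mathbb D)$, hence locally uniformly bounded. So the right side of (9) stays bounded as $r\to0$. By (8) and (9), the holomorphic functions $w_r$ are bounded in $L^2_{\rm loc}$. Along a sequence $r\to0$ they converge locally uniformly to a function $w_0$.

Since $W_r'=rw_r$, we get $W_r\to u$ and $M_r\to1$ locally uniformly. As $\int M_r\le\pi$ and $G$ vanishes at the boundary, $\int GM_r\to\int G$. Now Fatou's lemma, the lower semicontinuity of $I$ and (9) give
$$\int_{\mathbb D}G(\zeta)\,I\big(t_0,u,w_0(\zeta)\big)\le k(t_0)^2\int_{\mathbb D}G.$$
We take $w=w_0(\zeta)$ for a suitable $\zeta$. ∎

### §A.3 Integration along the path

The vector $w$ need not depend continuously on $(t,u)$, because the singularities of the divisor of $g_u$ can jump. We therefore solve a differential inclusion. For $s\in[0,1]$ and $u\ne0$, let
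$$F(s,u):=\big\{\gamma'(s)w\ :\ I(\gamma(s),u,w)\le k(\gamma(s))^2\,\mathsf M(\gamma(s),u)\big\}.$$
These sets are convex, non-empty by A.2.1, and locally bounded by (8). The graph of $F$ is closed, by (8) and the lower semicontinuity of $I$. Thus $F$ is upper semicontinuous with compact convex values.

For such a map, the inclusion $\dot u\in F(s,u)$ has a local Lipschitz solution for any initial condition. The solution can be continued as long as it stays in a compact subset of the domain [2, Chapter 2, §1]. Let $u(s)$ be a solution starting at $u_0$, and set $H_s=f_s^*\sqrt{\mu_{u(s)}}$.

Fix $x\in X_{\gamma(0)}$. The function $s\mapsto H_s(x)$ is continuous, and locally Lipschitz where it is positive. At such a point, if $\dot u=\gamma'w$, its derivative is
$$\operatorname{Re}\Big(\frac{\gamma'\Lambda}{m\,g_u}\Big)(f_s(x))\cdot H_s(x).$$
Let $\Gamma(s,x)$ be the modulus of this derivative, extended by $0$ where $H_s(x)=0$. Integrating the derivative of $\max(H_s(x),\varepsilon)$ and letting $\varepsilon\to0$, we get $|H_b(x)-H_a(x)|\le\int_a^b\Gamma(s,x)\,ds$.

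For almost every $s$ we have $\|\Gamma(s,\cdot)\|_{L^2}\le|\gamma'|I^{1/2}\le k|\gamma'|\,\|H_s\|_{L^2}$. Minkowski's inequality gives
$$\|H_b-H_a\|_{L^2}\le\int_a^bk(\gamma(s))\,|\gamma'(s)|\,\|H_s\|_{L^2}\,ds.\tag{10}$$
In particular $e^{-\ell(0,s)}\le\|H_s\|_{L^2}\le e^{\ell(0,s)}$. So $u(s)$ stays in a compact subset of $\mathbb C^N\setminus\{0\}$, and the solution exists on $[0,1]$.

By (10), the Lipschitz curve $H_s/\|H_s\|$ in the unit sphere of $L^2$ has speed at most $k|\gamma'|$. The sections $u_s:=\|H_s\|^{-m}u(s)$ therefore satisfy (i) and (ii). Theorem 0.1 is proved. ∎

## §B. Positive currents and Kähler–Einstein measures

To deduce Theorem 0.2 we approximate a current by divisors. Such approximations are classical (see [9]). We include a proof, following an argument of [12], because we need convergence of the measures.

Let $A$ be a positive line bundle on $\mathcal X$. For $m$ divisible by $l$ we put $L_m=\frac mlL+A$.

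**B.1 Lemma.** *Let $X$ be a fiber and $\mu\in\mathcal P(X,\beta)$. After replacing $A$ by a fixed multiple, there are sections $u_m$ of $mK_X+L_m$ with $\mu_{u_m}\to\mu$ in $L^1$.*

*Proof.* Let $\rho$ and $\rho_u$ be the densities of $\mu$ and $\mu_u$ with respect to a smooth volume form. The weight $(m-1)\varphi+\varphi_{L_m}$ on $(m-1)K_X+L_m$ has curvature at least that of $A$.

If $A$ is positive enough, the Ohsawa–Takegoshi theorem for a point (see [9]) gives a constant $C$, independent of $m$, with the following property. Whenever $\rho(x)>0$, there is a section $u$ with
$$\rho_u(x)^m=\rho(x)^{m-1},\qquad\int_X\rho_u^m\rho^{1-m}\le C.$$

Choose points $x_j$ such that the pairs $(x_j,\rho(x_j))$ are dense in the graph of $\rho$ over $\{\rho>0\}$. Let $u_{m,j}$ be the corresponding sections, and consider $u_m=\sum_{j\le m}c_ju_{m,j}$ with $c$ in the unit polydisk. For a given $j$, the inequality $|u_m(x_j)|<|u_{m,j}(x_j)|/(2m)$ holds for a proportion at most $1/(4m^2)$ of the vectors $c$. So we can choose $c$ with
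$$\rho_{u_m}(x_j)^m\ge\frac{\rho(x_j)^{m-1}}{4m^2}\quad(j\le m),\qquad\int_X\rho_{u_m}\le(Cm^2)^{1/m}.$$
The second bound follows from the triangle inequality and Hölder's inequality.

The functions $\log\rho_{u_m}$ are uniformly quasi-psh. They are uniformly bounded above, and do not tend to $-\infty$ along any subsequence. Let $\log\tilde\rho$ be a cluster value in $L^1$. By Hartogs' lemma $\tilde\rho(x_j)\ge\rho(x_j)$ for all $j$, so $\tilde\rho\ge\rho$ by upper semicontinuity. Since $\int\tilde\rho\le1$, we get $\tilde\rho=\rho$. Dominated convergence concludes the proof. ∎

*Proof of Theorem 0.2.* Apply B.1 to $\mu_0$, normalize the sections to have mass $1$, and apply Theorem 0.1 to each of them. The twisting forms $\beta_m=\beta+\frac im\partial\bar\partial\varphi_A$ tend to $\beta$. So the corresponding functions $k_m$ tend to $k$ uniformly along $\gamma$.

We obtain equicontinuous curves $s\mapsto f_s^*\mu_{m,s}$. For each $s$, the measures $\mu_{m,s}$ lie in the compact set $\mathcal P(X_{\gamma(s)},\beta_l)$. By Ascoli's theorem a subsequence converges for all $s$. The limit is $\beta$-positive and satisfies the required inequality. For the last assertion, apply the result also to the reversed path. ∎

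For Kähler–Einstein measures no selection is needed, because the fiber integrals are constant.

**B.2 Proposition.** *Let $\mu$ be $\beta$-positive on $\mathcal X$, with mass $1$ on every fiber. Then $\int_{X_t}Q\mu\ge0$ for all $t$, and the restrictions $\mu_t$ satisfy* (2).

*Proof.* Trivialize the family smoothly near $t_0$. The density of $\mu$ is bounded and upper semicontinuous, so $\int(\mu_t-\mu_{t_0})_+\to0$ as $t\to t_0$. Since the masses are equal, $t\mapsto\mu_t$ is continuous in $L^1$. In particular $R(t):=\int_{X_t}Q\mu$ is continuous.

As $M$ is constant, (4) gives $4\int_{X_t}|Dh|^2\le R(t)$ almost everywhere. Hence $R\ge0$ everywhere.

Let $\Omega_s=p^{-1}\{|t-\gamma(s)|<\varepsilon\}$. For small $\varepsilon$, the flow of $\gamma'V+\overline{\gamma'V}$ gives diffeomorphisms $F_s:\Omega_0\to\Omega_s$ covering translations. Since $h$ is real and belongs to $W^{1,2}_{\rm loc}$,
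$$\|F_b^*h-F_a^*h\|_{L^2(\Omega_0)}\le\int_a^b2|\gamma'|\,\|Dh\|_{L^2(\Omega_s)}\,ds\le\int_a^b|\gamma'|\Big(\int_{|t-\gamma(s)|<\varepsilon}R\,d\lambda\Big)^{1/2}ds.$$
Divide by $\sqrt\pi\,\varepsilon$ and let $\varepsilon\to0$, using the continuity just proved. ∎

*Proof of Theorem 0.3.* On each fiber let $\phi_\eta$ be the solution with minimal singularities of
$$\big\langle(\eta\omega+i\partial\bar\partial\phi_\eta)^n\big\rangle=e^{\phi_\eta}d\lambda(z).$$
The total mass of this measure is the volume $v_\eta(t)$ of the class.

Suppose first that $\eta>0$. By [14, Theorem 1.3], $v_\eta$ is independent of $t$, and the fiberwise solutions form a quasi-psh weight with $\eta\omega+i\partial\bar\partial\phi_\eta\ge0$ on $\mathcal X$. So B.2 applies to $v_\eta^{-1}e^{\phi_\eta}d\lambda$.

Now suppose that the fibers are of general type. If $0\le\eta'<\eta$, then $\phi_{\eta'}$ is a subsolution of the equation of $\phi_\eta$. The comparison principle [6, Corollary 2.3] gives
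$$\int_{\{\phi_\eta<\phi_{\eta'}\}}e^{\phi_{\eta'}}\le\int_{\{\phi_\eta<\phi_{\eta'}\}}e^{\phi_\eta}$$
on each fiber, so $\phi_{\eta'}\le\phi_\eta$.

As $\eta\to0$, the weights $\phi_\eta$ therefore decrease to a psh weight $\phi\ge\phi_0$ on $\mathcal X$. By continuity of the volume, $\int_{X_t}e^\phi=\lim v_\eta=v_0(t)$. Hence $v_0$ is constant and $\phi=\phi_0$ on every fiber. We apply B.2 once more. ∎

**B.3 Remark.** Let $\mathcal X=X\times\mathbb D$ with $X$ a compact curve, and $V=\partial_t+\xi$ with $\xi$ a vector field on $X$. If $X$ is elliptic and $\xi=\psi_{\bar z}\partial_z$ with $\psi$ real and non-constant, then $\delta=\psi_{z\bar z}$ is real and $\int q_V=\int\delta^2$. Along the real axis, the flat probability measure moves with initial speed $(\int q_V)^{1/2}$. For a flat $\omega$ this measure is $\mu^{\rm KE}$ for every $\eta>0$. Letting $\eta\to0$ shows that the constant in the first inequality of (2) cannot be lowered.

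## §C. Further applications

In this section $\beta=0$, and we write $\mathcal P(X)$ for $\mathcal P(X,0)$.

We begin with the metrics used in [4]. Let $B_m(t,\cdot)$ be the pointwise supremum of the densities of the measures $\mu_u$ of mass $1$, for $u\in H^0(X_t,mK_{X_t})$. Let $B_\infty(t,\cdot)$ be the supremum over $\mathcal P(X_t)$. These are the $m$-Bergman and the supercanonical volume forms ([21], [9]). An empty supremum is taken to be $0$.

**C.1 Corollary.** *Let $p$ be a Kähler family, and let $\overline D\times K$ be a compact product contained in a chart $(t,z)$, with $D$ a disk. There is a constant $C$, independent of $m$, such that*
$$\int_K|B_m(t,z)-B_m(t',z)|\,d\lambda(z)\le C|t-t'|^{\frac2{n+2}}\qquad(t,t'\in D).$$
*If $p$ is projective, the same holds for $m=\infty$.*

*Proof.* By the mean value inequality, all the densities involved are bounded near $\overline D\times K$ by one constant. Let $\varepsilon=|t-t'|$ be small, and let $\chi_r$ be a radial smoothing kernel with $r\geq\varepsilon$.

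Let $h'$ be the square root of a competitor on $X_{t'}$. Theorem 0.1 or 0.2 provides the square root $h$ of a competitor on $X_t$ with $\|f^*h'-h\|_{L^2}\le C\varepsilon$. Here $f$ is $C\varepsilon$-close in $C^1$ to the identity of the chart. As $\|\chi_r\|_{L^2}\le Cr^{-n}$ and $\|\nabla\chi_r\|_{L^1}\le C/r$, we get
$$h'\le h'*\chi_r\le h*\chi_r+C\varepsilon r^{-n}.$$
Taking suprema gives $\sqrt{B_m(t',\cdot)}\le\sqrt{B_m(t,\cdot)}*\chi_r+C\varepsilon r^{-n}$.

The function $\sqrt{B_m(t,\cdot)}$ agrees almost everywhere with a bounded psh function. So it differs from its convolution by $O(r^2)$ in $L^1(K)$. Take $r=\varepsilon^{1/(n+2)}$ and exchange the roles of $t$ and $t'$. ∎

Theorem 0.4 follows from the next lemma, which says that the compact sets $\mathcal P(X_j)$ become arbitrarily large near a non-klt limit.

**C.2 Lemma.** *Let $\mathcal Y\to B$ be a stable family and $b_j\to b$, where $Y_{b_j}$ is the canonical model of a projective manifold $X_j$. Suppose that $Y_b$ is not a normal klt variety. After passing to a subsequence, the following holds for every $N$: for $j$ large, $\mathcal P(X_j)$ contains $N$ points at mutual distances at least $1/2$.*

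*Proof. Step 1: a semistable model.* By noetherian induction we may pass to a subsequence and replace $B$ by its Zariski closure, so that $B$ is irreducible and every proper Zariski closed subset contains only finitely many terms. The generic fiber then has canonical singularities.

We use semistable reduction [1]. After an alteration of $B$, the base is smooth and there is a projective birational morphism $\nu:\mathcal W\to\mathcal Y$, with $\mathcal W$ smooth, such that $\mathcal W\to B$ has local equations
$$t_i=\prod_{a\in J_i}z_a$$
for disjoint non-empty sets $J_i$. The alteration is proper, so a subsequence of $(b_j)$ lifts to a convergent sequence. For $j$ large, $W_{b_j}$ is smooth and birational to $Y_{b_j}$. The total space $\mathcal Y$ has canonical singularities, because the base is smooth and the generic fiber is canonical [13, Chapter 4]. Hence relative pluricanonical forms on $\mathcal Y$ pull back to holomorphic ones on $\mathcal W$.

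Let $\Sigma$ be the critical locus of $\mathcal W\to B$. Locally it is the union of the sets $\{z_a=z_{a'}=0\}$ with $a\ne a'$ in the same $J_i$. Its fibers have dimension less than $n$, so $\nu(\Sigma)$ contains no component of $Y_b$.

Take $m$ large and divisible. Over a neighborhood of $b$ we can choose generating sections $\sigma_\alpha$ of $mK_{\mathcal Y/B}$. We can also choose a section $\tau$ which vanishes on $\nu(\Sigma)$ but not identically on any component of $Y_b$. We scale $\tau$ so that
$$g:=\frac{|\tau|^2}{\sum|\sigma_\alpha|^2}\le1.$$
For $0<c\le1/m$, consider on the fibers the measures
$$g^c\Big(\sum|\sigma_\alpha|^2\Big)^{1/m}=|\tau|^{2c}\Big(\sum|\sigma_\alpha|^2\Big)^{\frac1m-c}.$$
Let $Z_j(c)$ be the mass on $Y_{b_j}$, and $Z(c)$ the mass on the regular part of $Y_b$. Dividing by $Z_j(c)$ gives an element $\mu_{c,j}$ of $\mathcal P(X_j)$.

*Step 2: estimates of the masses.* We claim that
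$$\limsup_jZ_j(c)<\infty,\qquad\liminf_jZ_j(c)\ge Z(c)>0,\qquad\lim_{c\to0}Z(c)=\infty.\tag{11}$$

For the first bound, work in a chart of $\mathcal W$, on the region where $|z_{a_i}|$ is smallest among the $|z_a|$ with $a\in J_i$, for each $i$. The variables other than the $z_{a_i}$ are coordinates on a smooth fiber. Let $J=\bigcup_i(J_i\setminus\{a_i\})$, a set with at most $n$ elements. In these coordinates, the density of $(\sum|\sigma_\alpha|^2)^{1/m}$ is at most $C\prod_{a\in J}|z_a|^{-2}$.

The function $g\circ\nu$ is smooth and vanishes on $\Sigma$. So on this region $g\le C|z_a|$ for each $a\in J$. Our density is thus at most $C\prod_{a\in J}|z_a|^{-2+c/n}$, which is integrable and independent of the fiber. Finitely many charts cover a neighborhood of $W_b$, which proves the first bound.

The second bound is Fatou's lemma on the locus where $\mathcal Y\to B$ is smooth. For the third, monotone convergence shows that the limit is the mass of $(\sum|\sigma_\alpha|^2)^{1/m}$ on the regular part of $Y_b$. If $Y_b$ is not normal, this measure has a logarithmic pole along the double locus. If $Y_b$ is normal, finiteness of the mass is equivalent to the klt property. In both cases the mass is infinite.

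*Step 3: separation.* For $0<\varepsilon<1$ we have
$$\mu_{c,j}\{g<\varepsilon\}\le\varepsilon^{c/2}\,\frac{Z_j(c/2)}{Z_j(c)},\qquad\mu_{c',j}\{g\ge\varepsilon\}\le\varepsilon^{-1/m}\,\frac{Z_j(1/m)}{Z_j(c')}.$$
Suppose that $c_1,\dots,c_r$ have been chosen. By (11), we can fix $\varepsilon$ so that the first quantity is at most $1/4$ for $c=c_1,\dots,c_r$ and all large $j$. We can then fix $c'=c_{r+1}$ so that the second is at most $1/4$ for all large $j$.

It follows that $\|\mu_{c_i,j}-\mu_{c_{r+1},j}\|_{L^1}\ge1$ for $i\le r$. The Hellinger distances are therefore at least $1/2$, and the lemma follows by induction on $r$. ∎

*Proof of Theorem 0.4.* Choose $j_0$ such that $d_T(X_{j_0},X_j)<1/10$ for all $j\ge j_0$. Cover the compact set $\mathcal P(X_{j_0})$ by $N_0$ balls of radius $1/10$.

Apply Theorem 0.2 along a chain of length less than $1/10$. We get a diffeomorphism $f:X_{j_0}\to X_j$ such that $f^*\mathcal P(X_j)$ lies within $1/10$ of $\mathcal P(X_{j_0})$. Diffeomorphisms preserve $d$, so $\mathcal P(X_j)$ is covered by $N_0$ sets of diameter at most $2/5$. It therefore cannot contain $N_0+1$ points at mutual distances at least $1/2$. By C.2, $Y_b$ is normal and klt. ∎

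**Question.** Inequality (4) holds for every smooth family of compact complex manifolds. The Kähler hypothesis enters the proof of Theorem 0.1 only through A.0. Does Theorem 0.1, with $L$ trivial, remain true near a fiber that is only bimeromorphic to a Kähler manifold, perhaps with a larger constant? A positive answer would give the invariance of plurigenera for all small deformations of such manifolds.
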